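# The sharp decay threshold for inverse scattering at fixed energy

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the scattering amplitude at one positive energy determines every bounded, exponentially decaying potential in the plane, with no smallness or smoothness assumption. More generally, in every dimension $d\ge2$ and for regular weights $\omega$, uniqueness holds for potentials that are $O(e^{-\omega(|x|)})$ if and only if $\int_1^\infty\omega(r)r^{-2}dr=\infty$. The negative half produces transparent Schwartz potentials in every dimension, including three. The method also removes the large-energy hypothesis from Santacesaria's logarithmic stability estimate for the planar Gel'fand–Calderón problem.

## 1. Introduction

Let $d\ge2$ and $E>0$, and let $V\in L^\infty(\mathbb R^d)$ decay faster than any power. Write
$$L^2_s=\langle x\rangle^{-s}L^2,\qquad \mathcal T=\bigcup_sL^2_{-s},\qquad \mathcal R=\bigcap_sL^2_s .$$
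With $G^+=(-\Delta-E-i0)^{-1}$, the scattering solutions $\psi_V(\cdot,\theta)\in\mathcal T$ and the scattering amplitude are defined, for $\theta,\theta'\in S^{d-1}$, by
$$\psi_V+G^+V\psi_V=e^{i\sqrt E\theta\cdot x},\qquad A_V(\theta',\theta)=\int e^{-i\sqrt E\theta'\cdot x}V(x)\psi_V(x,\theta)\,dx. \tag{1}$$
For real $V$ the first equation is uniquely solvable [Ag]. For complex $V$ we assume this whenever we speak of $A_V$. The basic question is how fast $V$ must decay in order to be determined by $A_V$.

### Known results

* For $d\ge3$, exponential decay suffices (Novikov [N2]; see also [ER, UV]).
* For $d=2$, exponential decay suffices if one of the two potentials is small compared with the energy (Novikov [N1], Grinevich–Novikov [GN1, Theorem 3]).
* For $d=2$ without smallness, uniqueness for compact support follows from Bukhgeim's theorem [Bu], recently extended to $L^p$ for all $p>1$ [CW, F]. The best result I know for noncompact support is due to Guillarmou, Salo and Tzou [GST]. It requires $V\in C^{1,\alpha}$ and $V=O(e^{-\gamma|x|^2})$ for every $\gamma>0$.
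* For $d=2$ there are nonzero Schwartz potentials that are *transparent*, meaning $A_V\equiv0$ [GN1]. For $d=3$ the transparent potentials of Newton and Sabatier decay like $|x|^{-3/2}$ [Ne, Sab]. The survey [GN2, §2] lists the construction of rapidly decaying ones as an open problem.

### New results

A *weight* is a concave function $\omega\in C^1[0,\infty)$ with $\omega(0)=0$ such that $r\omega'(r)$ increases strictly to $\infty$. A weight is increasing and subadditive, and $\omega(r)/\log r\to\infty$. Examples are $r$, and $r/\log^\beta(c+r)$ with $\beta>0$ and $c$ large.

Let $\mathcal V_\omega$ be the set of measurable $V:\mathbb R^d\to\mathbb C$ with $|V(x)|\le Ce^{-a\omega(|x|)}$ for some $a,C>0$. The decisive condition is
$$\int_1^\infty\frac{\omega(r)}{r^2}\,dr=\infty. \tag{2}$$

**Theorem 1.** *Let $d\ge2$ and $E>0$, and let $\omega$ be a weight.*

*(a) If (2) holds, $V_1,V_2\in\mathcal V_\omega$ and $A_{V_1}=A_{V_2}$, then $V_1=V_2$.*

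*(b) If (2) fails, there is a real radial Schwartz function $V\not\equiv0$ with $A_V\equiv0$ and $|\partial^\alpha V(x)|\le C_\alpha e^{-\omega(|x|)}$ for all $\alpha$.*

Part (a) with $d=2$ and $\omega(r)=r$ settles the planar problem for exponentially decaying potentials. Part (b) with $d=3$ solves the problem in [GN2]. In every dimension $d\geq 2$, the decay $\exp(-|x|/\log^\beta|x|)$ gives uniqueness exactly when $\beta\le1$.

Part (a) comes from a completeness theorem.

**Theorem 2.** *Let $d\ge2$ and $E>0$. Assume (2), and let $V_1,V_2,q\in\mathcal V_\omega$. If $\int qu_1u_2\,dx=0$ for all solutions $u_j\in\mathcal T$ of $(-\Delta+V_j-E)u_j=0$, then $q=0$.*

In the plane, the obstacle for large potentials is the set of *exceptional points*, where Faddeev's solutions are singular (see [LNV]). The same obstacle limits stability theory. Santacesaria [S1, S2, S3] proved estimates whose logarithmic exponent grows with smoothness, but he excluded exceptional points by assuming that $|E|$ is large or that the potential is of conductivity type. The estimates for general potentials [NS, BIY] have bounded exponents. Our method removes this restriction.

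**Theorem 3.** *Let $D\subset\mathbb R^2$ be a bounded $C^2$ domain, $E\in\mathbb R$ and $\ell\ge2$. Let $v_1,v_2$ be complex potentials supported in $\overline D$ with $\|v_j\|_{H^\ell(\mathbb R^2)}\le N$, for which $E$ is not a Dirichlet eigenvalue. Let $\delta$ be the $H^{1/2}\to H^{-1/2}$ norm of the difference of their Dirichlet-to-Neumann maps at energy $E$. Then, with $C=C(D,E,N,\ell)$,*
$$\|v_1-v_2\|_{L^2}\le C\big(\log(3+\delta^{-1})\big)^{-\ell},\qquad \|v_1-v_2\|_{L^\infty}\le C\big(\log(3+\delta^{-1})\big)^{-(\ell-1)}.$$

Since $W^{m,1}(\mathbb R^2)\subset H^{m-1}(\mathbb R^2)$, this gives the first estimate of [S1, Theorem 1.1], with its exponent $m-2$, at every energy.

### Method

We first continue the orthogonality relation from real to complex momenta. This idea comes from [N2, ER, UV]; we replace analyticity by quasianalyticity. For $d\ge3$ nothing more is needed.

The main new step concerns the plane. By allowing a polynomial factor in the growth of solutions, we construct a right inverse of the Schrödinger operator that is smooth *through* the exceptional points. Its derivatives in the complex momentum are homogeneous solutions, so they satisfy the orthogonality relation. Stokes' theorem in the momentum then recovers $q$.

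For Theorem 1(b), we rewrite transparency exactly as the vanishing of the Born amplitude of a modified potential, and solve that equation by contraction.

### Conventions

By scaling, we take $E=1$ in Theorems 1 and 2. Put $L_V=-\Delta-1+V$ and $\langle f,g\rangle=\int fg$. Transposes refer to this bilinear pairing. In §§2–4 we assume (2). After multiplying $\omega$ by a constant, we may assume that $q$ and the potentials are bounded by $Cw^2$, where
$$w(x)=e^{-2\omega(|x|)}.$$

## 2. Theorem 2 implies Theorem 1(a)

This reduction is standard; compare [UV]. Since $G^+$ is symmetric, (1) gives
$$\int(V_1-V_2)\,\psi_{V_1}(x,\theta)\,\psi_{V_2}(x,\theta')\,dx=A_{V_1}(-\theta',\theta)-A_{V_2}(-\theta,\theta').$$
Applied to the pair $(V_2,V_2)$, this shows $A_{V_2}(-\theta,\theta')=A_{V_2}(-\theta',\theta)$. Thus the integral vanishes when $A_{V_1}=A_{V_2}$.

To apply Theorem 2 with $q=V_1-V_2$, it suffices to show the following: if $u\in\mathcal T$ and $L_Vu=0$, then $wu$ lies in the $L^2$-closed span of the functions $w\psi_V(\cdot,\theta)$.

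The function $h=u+G^+Vu\in\mathcal T$ solves $L_0h=0$. Suppose $\varphi\in L^2$ annihilates all $we^{i\theta\cdot x}$. Then $\widehat{w\varphi}$ belongs to every $H^k$ and vanishes on the unit sphere. Dividing it by $|\xi|^2-1$ gives $w\varphi=L_0v$ with $v,\nabla v,\nabla^2v\in\mathcal R$. Hence $\langle\varphi,wh\rangle=\langle L_0v,h\rangle=0$.

So $wh$ lies in the closed span of the $we^{i\theta\cdot x}$. The operator $1+wG^+Vw^{-1}$ is an injective compact perturbation of the identity on $L^2$. Applying its inverse proves the claim.

## 3. Continuation to complex momenta

### 3.1. Faddeev's Green function

Let $Z=[0,\infty)\times S^{d-1}$. For $\eta=(t,\theta)\in Z$ write
$$\eta\cdot x=t\,\theta\cdot x,\qquad -\eta=(t,-\theta),\qquad \kappa=\sqrt{1+t^2}.$$
Decompose $x=x_1\theta+x'$ with $x'\perp\theta$. Define $G_\eta$ by its Fourier transform in $x'$, with $\lambda=\sqrt{|\xi'|^2-1}$:
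$$\widetilde G_\eta(x_1,\xi')=\begin{cases}e^{-\lambda|x_1|}/(2\lambda),&|\xi'|>\kappa,\\ 1_{\{x_1<0\}}\sinh(\lambda x_1)/\lambda,&|\xi'|<\kappa.\end{cases} \tag{3}$$
Both expressions are fundamental solutions of $-\partial_1^2+\lambda^2$. So $G_\eta$ is a fundamental solution of $L_0$, and $G_\eta(-x)=G_{-\eta}(x)$.

Put $g_\eta=e^{\eta\cdot x}G_\eta$. We use the same letters for the convolution operators. For $t>0$ and $|\xi'|\ne\kappa$, the function $\tilde g_\eta$ is integrable in $x_1$. Hence, for $t>0$, $g_\eta$ is the usual Faddeev multiplier $(|\xi|^2-\kappa^2+2it\theta\cdot\xi)^{-1}$.

When $d=2$, write $\theta=(\cos\phi,\sin\phi)$ and $(a,b)^\perp=(-b,a)$, and set
$$\zeta_\pm=-t\theta\pm i\kappa\theta^\perp,\qquad e_\pm(x)=e^{\zeta_\pm\cdot x}.$$
Then $L_0e_\pm=0$ and $\partial_\phi\zeta_\pm=\zeta_\pm^\perp=\pm i\kappa\,\partial_t\zeta_\pm$.

The next lemma contains the estimate of [SU] and the $\bar\partial$-identity underlying [GM, N1], in a form valid down to $t=0$.

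**Lemma 1.** *(a) $\|g_\eta\|_{L^2_d\to L^2_{-d}}\le C/(1+t)$.*

*(b) $\partial_tG_\eta=-e^{-\eta\cdot x}k_\eta$, where $k_\eta(x)=\dfrac{\kappa^{d-3}}{2(2\pi)^{d-1}}\displaystyle\int_{S^{d-2}}e^{i\kappa\sigma\cdot x'}d\sigma$.*

*(c) If $d=2$, then $\partial_tG_\eta=-\dfrac{e_++e_-}{4\pi\kappa}$ and $\partial_\phi G_\eta=\dfrac{e_+-e_-}{4\pi i}$.*

*Proof.* (a) For $|\xi'|>\kappa$ we have $|\tilde g_\eta|\le1/(2\lambda)\le1/(2t)$. For $|\xi'|<\kappa$ we have
$$|\tilde g_\eta|\le e^{-t|x_1|}\sinh(t|x_1|)/t\le\min\big(|x_1|,1/(2t)\big).$$
Plancherel's theorem in $x'$ gives the bound $C/t$.

For a uniform bound, split $\tilde g_\eta$ into a part bounded by $1+|x_1|$ and a part bounded by $\lambda^{-1}1_{\{1<|\xi'|<2\}}$. Plancherel's theorem handles the first part. The second is uniformly integrable in $\xi'$, so it gives a bounded convolution kernel.

(b) The first expression in (3) minus the second equals $e^{-\lambda x_1}/(2\lambda)$. Hence
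$$\widetilde G_{(t,\theta)}-\widetilde G_{(0,\theta)}=-1_{\{1<|\xi'|<\kappa\}}\,e^{-\lambda x_1}/(2\lambda).$$
Invert the Fourier transform in polar coordinates, using $|\xi'|\,d|\xi'|=\lambda\,d\lambda$, and differentiate in $t$.

(c) The first formula is (b). For the second, let $x_2=\theta^\perp\cdot x$. Then $\partial_\phi G_\eta=(x_2\partial_1-x_1\partial_2)G_\eta$, whose partial Fourier transform is $i(\partial_{\xi'}\partial_1-\xi'x_1)\widetilde G_\eta$. This operator annihilates both expressions in (3). Only the jumps of $\partial_1\widetilde G_\eta$ at $\xi'=\pm\kappa$ remain, and they contribute $-\frac i2e^{-tx_1}(\delta_\kappa-\delta_{-\kappa})$. ∎

Below, $\eta$ varies along a ray with $\theta$ fixed or, if $d=2$, over $Z$. Call a family $u(\eta)$ *admissible* if, for each $n$ and locally in $\eta$, the family $e^{\eta\cdot x}u(\eta)$ is $C^n$ with values in some $L^2_{-s}$. Derivatives of admissible families are admissible.

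By Lemma 1, every $\eta$-derivative of the kernel $g_\eta$ is a polynomial times $g_\eta$ plus a polynomially bounded function. Thus $g_\eta:L^2_s\to L^2_{-s}$ is $C^n$ in $\eta$ when $s$ is large. It follows that $G_\eta Vu$ is admissible whenever $u$ is, and that it can be differentiated by Leibniz's rule.

Define $T_V(\eta)=wg_\eta Vw^{-1}$ on $L^2$. It is compact by elliptic regularity, and its norm is $O(1/t)$. For $u,F\in e^{-\eta\cdot x}\mathcal T$, the equation
$$u+G_\eta Vu=F \tag{4}$$
is equivalent to $(1+T_V(\eta))z=we^{\eta\cdot x}F$ for $z\in L^2$. The correspondence is
$$z=we^{\eta\cdot x}u,\qquad u=F-e^{-\eta\cdot x}g_\eta(Vw^{-1}z). \tag{5}$$
If $F$ is admissible and $z$ is smooth in $\eta$, then $u$ is admissible. We call $\eta$ *exceptional* for $V$ if $1+T_V(\eta)$ is not invertible.

### 3.2. Quasianalyticity along rays

Define $r_n$ by $r_n\omega'(r_n)=n$. By concavity, $r_n/n=1/\omega'(r_n)$ is nondecreasing. The function $r^ne^{-\omega(r)}$ is maximal at $r_n$, so
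$$r^je^{-\omega(r)}\le r_n^j\quad(0\le j\le n),\qquad n\le Cr_n. \tag{6}$$
Moreover, by (2) and integration by parts,
$$\sum_n\frac1{r_n}=\int_0^\infty\#\{n:r_n\le r\}\,\frac{dr}{r^2}\ge\int_1^\infty(r\omega'(r)-1)\frac{dr}{r^2}=\infty.$$

Let $\mathcal Q$ be the class of smooth Banach-space-valued functions on an interval that satisfy $\|F^{(n)}\|\le C^{n+1}r_n^n$, $n\geq 1$, on each compact subinterval. By the Denjoy–Carleman theorem [Hö, Theorem 1.3.8], a scalar function in $\mathcal Q$ that vanishes to infinite order at one point, possibly an endpoint, is identically zero.

**Lemma 2.** *(a) $\mathcal Q$ is preserved by composition with holomorphic maps between Banach spaces. In particular it is preserved by products and inverses.*

*(b) Let $a(t)\in\mathbb R^d$ and the coefficients of a polynomial $P(t,\cdot)$ be real analytic for $t\ge0$. Then $wP(t,x)e^{ia(t)\cdot x}$ is in $\mathcal Q$, with values in $L^2$.*

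*(c) For fixed $\theta$, the operator $T_V(t,\theta)$ is in $\mathcal Q$ on $[0,\infty)$.*

*Proof.* (a) For $1\le j\le n$ we have $\|F^{(j)}\|/j!\le(Cr_j/j)^j\le(Cr_n/n)^j$. If $\Psi$ is holomorphic, then
$$\frac{(\Psi\circ F)^{(n)}}{n!}=\sum_k\ \sum_{\substack{n_1+\dots+n_k=n\\ n_i\ge1}}\frac{\Psi^{(k)}(F)}{k!}\Big(\frac{F^{(n_1)}}{n_1!},\dots,\frac{F^{(n_k)}}{n_k!}\Big).$$
There are $2^{n-1}$ terms. By Cauchy's estimates, each is at most $C^{n+1}(r_n/n)^n$.

(b) Cauchy's estimate on a circle of radius $cn/(n+|x|)$ gives
$$|\partial_t^n(Pe^{ia\cdot x})|\le C^{n+1}(n+|x|)^n\langle x\rangle^{\deg P}.$$
Now use (6) with one factor $e^{-\omega}$ of $w$. The other factor gives square integrability.

(c) By Lemma 1(b),
$$\partial_t^ng_\eta=x_1^ng_\eta-\sum_{j<n}x_1^{n-1-j}\partial_t^jk_\eta .$$
Expand $(x_1-y_1)^n$ and use (6) and Lemma 1(a). This shows that the first term contributes at most $C(2r_n)^n$ to $\|w(\partial_t^ng_\eta)w\|$. As in (b), the sum is bounded by $C^{n+1}(n+|x|)^n$. By (6), its contribution has Hilbert–Schmidt norm at most $C^{n+1}r_n^n$. Finally, $T_V=(wg_\eta w)(V/w^2)$. ∎

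**Lemma 3.** *Fix $\theta$. Each $t_0\ge0$ lies in a relatively open interval of $[0,\infty)$ on which there are a scalar function $\gamma\in\mathcal Q$ and an operator function $B\in\mathcal Q$ with*
$$(1+T_V(t,\theta))B(t)=\gamma(t).$$
*The zeros of $\gamma$ are exactly the exceptional points. They have finite order, and hence are isolated.*

*Proof.* Choose $\iota:\mathbb C^k\to L^2$ and $\varpi:L^2\to\mathbb C^k$ such that $Y=1+T_V+\iota\varpi$ is invertible at $t_0$, and hence nearby. Put $M=1-\varpi Y^{-1}\iota$. Then $1+T_V$ is invertible exactly when $M$ is. Take
$$\gamma=\det M,\qquad B=\gamma Y^{-1}+Y^{-1}\iota\,\mathrm{adj}(M)\,\varpi Y^{-1}.$$
These satisfy the identity, and they are in $\mathcal Q$ by Lemma 2.

On each such interval, either every point is exceptional or all zeros of $\gamma$ have finite order. Overlapping intervals fall under the same alternative, and large $t$ is not exceptional. By connectedness, the second alternative always holds. ∎

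An *exponential family for $\theta$* is a family $h(t)=e^{-t\theta\cdot x}P(t,x)e^{ia(t)\cdot x}$ with $L_0h(t)=0$, where $P$ and $a$ are as in Lemma 2(b).

Call $\eta$ *good* if $-\eta$ is not exceptional for $V_1$ and $\eta$ is not exceptional for $V_2$. By Lemma 3, good points are dense on every ray.

**Proposition 4.** *Assume the hypotheses of Theorem 2. Let $h_1$ and $h_2$ be exponential families for $-\theta$ and $\theta$. If $\eta=(t,\theta)$ is good, then the solutions of*
$$u_1+G_{-\eta}V_1u_1=h_1(t),\qquad u_2+G_\eta V_2u_2=h_2(t)$$
*satisfy $\int qu_1u_2\,dx=0$.*

*Proof.* Work on an interval where Lemma 3 gives $\gamma_1,B_1$ for $(V_1,-\theta)$ and $\gamma_2,B_2$ for $(V_2,\theta)$. Put $z_j=B_j(wP_je^{ia_j\cdot x})\in\mathcal Q$. By (5), $z_j$ corresponds to an admissible family $U_j$ solving (4) with right side $\gamma_jh_j$. Thus $L_{V_j}U_j=0$, and $U_j=\gamma_ju_j$ at good points. The function
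$$\Phi(t)=\int qU_1U_2\,dx=\int qw^{-2}z_1z_2\,dx$$
is in $\mathcal Q$.

Consider first an interval containing $0$. Every $\partial_t^nU_j(0)$ belongs to $\mathcal T$ and is annihilated by $L_{V_j}$. By Leibniz's rule and the hypothesis, $\Phi$ vanishes to infinite order at $0$. So $\Phi\equiv0$ on this interval.

On an overlapping interval, the corresponding function $\Phi$ vanishes at the good points of the overlap. It therefore vanishes identically. A finite chain of intervals reaches any given $t$. ∎

### 3.3. Proof of Theorem 2 for $d\ge3$

Let $|p|<2$. Choose orthonormal vectors $\theta,e$ perpendicular to $p$, and set
$$a_{1,2}(t)=-p/2\pm(\kappa^2-|p|^2/4)^{1/2}e .$$
Apply Proposition 4 to $h_1=e^{t\theta\cdot x+ia_1\cdot x}$ and $h_2=e^{-t\theta\cdot x+ia_2\cdot x}$, and let $t\to\infty$. Since $\|T_{V_j}\|\to0$, we obtain $\hat q(p)=0$.

By Lemma 2(b), the restriction of $\hat q$ to each ray from the origin is in $\mathcal Q$. Hence $\hat q\equiv0$. ∎

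## 4. Proof of Theorem 2 in the plane

Let $d=2$. Sections 4.1–4.3 do not use the orthogonality hypothesis.

### 4.1. Passing through the exceptional points

Let $\mathcal H(\eta)$ be the linear span of the functions $\partial_t^ne_\pm$, $n\ge0$. Each $\partial_t^ne_\pm$ is an exponential family. Since $\partial_\phi e_\pm=\pm i\kappa\partial_te_\pm$, all $\eta$-derivatives of $e_\pm$ lie in $\mathcal H(\eta)$.

Lemma 1(c) and the identity $e_\pm(x-y)=e_\pm(x)e_\pm(-y)$ therefore give
$$(\partial_\eta^\alpha G_\eta)f\in\mathcal H(\eta)\qquad\text{for }|\alpha|\ge1,\ f\in e^{-\eta\cdot x}\mathcal R. \tag{7}$$

**Lemma 5.** *For every $\eta_0\in Z$, exceptional or not,*
$$\operatorname{Ran}(1+T_V(\eta_0))+we^{\eta_0\cdot x}\mathcal H(\eta_0)=L^2 .$$

*Proof.* The left side contains a closed subspace of finite codimension, so it is closed. It suffices to show that it contains $we^{\eta_0\cdot x}F$ for each $F\in C_c^\infty$.

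Apply Lemma 3 on the ray through $\eta_0=(t_0,\theta)$. By (5), the family $z=B(t)(we^{\eta\cdot x}F)$ gives an admissible $U$ with
$$U+G_\eta VU=\gamma(t)F.$$
Choose $n$ with $\gamma^{(n)}(t_0)\ne0$, and differentiate $n$ times at $t_0$. By (7), every term in which a derivative falls on $G_\eta$ lies in $\mathcal H(\eta_0)$. Thus
$$U^{(n)}+G_{\eta_0}VU^{(n)}\in\gamma^{(n)}(t_0)F+\mathcal H(\eta_0).$$
Multiplying by $we^{\eta_0\cdot x}$ proves the claim. ∎

Fix $t_*$ so large that, for $t\ge t_*$, we have $\|T_V(\eta)\|\le\frac12$ and $g_\eta V$ has norm at most $\frac12$ on $L^2_{-2}$. For such $t$ put
$$\mathcal G_{V,\eta}=(1+G_\eta V)^{-1}G_\eta .$$
The Neumann series shows that its transpose is $\mathcal G_{V,-\eta}$.

**Proposition 6.** *For each $f\in C_c^\infty$ there is an admissible family $u(\eta)$, defined on all of $Z$, with the following properties.*

1. *$L_Vu(\eta)=f$.*
2. *Each of $\partial_tu$ and $\partial_\phi u$ solves (4) with a right side in $\mathcal H(\eta)$.*
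3. *$u(\eta)=\mathcal G_{V,\eta}f$ for $t\ge t_*+1$.*

*Proof.* For $c\in\mathbb C^{2M}$ put $H_\eta c=\sum_{n<M}\sum_\pm c_{n,\pm}\partial_t^ne_\pm$. Define
$$S(\eta):L^2\oplus\mathbb C^{2M}\to L^2,\qquad S(\eta)(z,c)=(1+T_V(\eta))z-we^{\eta\cdot x}H_\eta c .$$
By Lemma 5, for each $\eta$ this map is onto when $M$ is large. Surjectivity is an open condition, so one $M$ works on the compact set $\{t\le t_*+1\}$.

On that set $S^*(SS^*)^{-1}$ is a smooth right inverse. For $t>t_*$, so is $((1+T_V)^{-1},0)$. A partition of unity in $t$ joins them into a smooth right inverse $\Sigma(\eta)$ on $Z$, equal to the second one for $t\ge t_*+1$.

Set $(z,c)=\Sigma(\eta)(we^{\eta\cdot x}G_\eta f)$. By (5) we obtain an admissible family with
$$u+G_\eta Vu=G_\eta f+H_\eta c(\eta).$$
Applying $L_0$ gives property 1, and property 3 holds by construction. For $\partial=\partial_t$ or $\partial_\phi$,
$$\partial u+G_\eta V\partial u=(\partial G_\eta)(f-Vu)+\partial(H_\eta c). \tag{8}$$
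The right side lies in $\mathcal H(\eta)$ by (7). ∎

### 4.2. Stokes' theorem in the momentum

Let $f_1,f_2\in C_c^\infty$. Let $u_2(t,\phi)$ be the family of Proposition 6 for $(V_2,f_2)$, evaluated at $\eta$. Let $u_1(t,\phi)$ be the family for $(V_1,f_1)$, evaluated at $-\eta$. Their exponential factors cancel, so
$$I(t)=\int_0^{2\pi}\!\!\int q\,u_1\,\partial_\phi u_2\,dx\,d\phi$$
is a smooth function of $t\ge0$. Integrating by parts in $\phi$ gives
$$I'(t)=\int_0^{2\pi}\!\!\int q\,(\partial_tu_1\,\partial_\phi u_2-\partial_\phi u_1\,\partial_tu_2)\,dx\,d\phi . \tag{9}$$
Since $\int_0^{2\pi}\partial_\phi u_2\,d\phi=0$, we also have
$$I(0)=\int_0^{2\pi}\!\!\int q\,\big(u_1(0,\phi)-u_1(0,0)\big)\,\partial_\phi u_2(0,\phi)\,dx\,d\phi . \tag{10}$$
The sources $f_j$ do not depend on $\eta$. So in (9) and (10), $q$ is integrated only against products of a solution of $L_{V_1}U=0$ and a solution of $L_{V_2}U=0$.

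### 4.3. Large momenta

For large $t$ define
$$\psi_\pm=e_\pm-\mathcal G_{V_2,\eta}V_2e_\pm,\qquad \psi^*_\pm=e_\pm^{-1}-\mathcal G_{V_2,-\eta}V_2e_\pm^{-1},\qquad \chi_\pm=\mathcal G_{V_1,\eta}(q\psi_\pm).$$
They satisfy $L_{V_2}\psi_\pm=L_{V_2}\psi_\pm^*=0$ and $L_{V_1}\chi_\pm=q\psi_\pm$. By elliptic regularity they are continuous in $\phi$ with values in $C^1_{\rm loc}$.

Transposition gives $\langle e_\pm^{-1},f_2-V_2u_2\rangle=\langle\psi_\pm^*,f_2\rangle$. So (8), with $c=0$, and Lemma 1(c) give
$$\partial_\phi u_2=\frac1{4\pi i}\sum_\pm\pm\,\psi_\pm\,\langle\psi^*_\pm,f_2\rangle . \tag{11}$$
Also $\langle u_1,q\psi_\pm\rangle=\langle f_1,\chi_\pm\rangle$. Therefore
$$I(t)=\frac1{4\pi i}\iint K_t(x,y)f_1(x)f_2(y)\,dx\,dy,\qquad K_t(x,y)=\int_0^{2\pi}\sum_\pm\pm\,\chi_\pm(x)\psi^*_\pm(y)\,d\phi . \tag{12}$$

We recover $q$ from the vector field $X_t(x)=\nabla_y^\perp K_t(x,y)|_{y=x}$. Put
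$$\mu_\pm=e_\pm^{-1}\psi_\pm,\qquad \mu^*_\pm=e_\pm\psi^*_\pm,\qquad m_\pm=e_\pm^{-1}\chi_\pm,\qquad g^\pm=e_\pm^{-1}G_\eta e_\pm .$$
The operator $g^\pm$ is the Fourier multiplier $1/p_\pm$, where $p_\pm=|\xi|^2-2i\zeta_\pm\cdot\xi$. Both $g^\pm$ and its transpose satisfy the bound of Lemma 1(a), and
$$\mu_\pm=1-g^\pm V_2\mu_\pm,\qquad \mu_\pm^*=1-(g^\pm)^{\mathsf T}V_2\mu_\pm^*,\qquad m_\pm=g^\pm(q\mu_\pm-V_1m_\pm). \tag{13}$$

**Lemma 7.** *Let $\Pi_t$ be the Fourier multiplier $1_{\{|\xi|<2\kappa\}}$. Then*
$$\operatorname{div}X_t=2\pi i\,\Pi_tq+\operatorname{div}\mathcal E_t, \tag{14}$$
*where*
$$\mathcal E_t=\int_0^{2\pi}\sum_\pm\pm\Big[m_\pm\big(\nabla^\perp\mu_\pm^*-\zeta_\pm^\perp(\mu^*_\pm-1)\big)-\zeta_\pm^\perp(m_\pm-g^\pm q)\Big]d\phi .$$
*Moreover, $\mathcal E_t\to0$ in $L^1_{\rm loc}$ as $t\to\infty$.*

*Proof.* We have $\chi_\pm\nabla^\perp\psi^*_\pm=m_\pm(\nabla^\perp\mu^*_\pm-\zeta^\perp_\pm\mu^*_\pm)$. Hence
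$$X_t-\mathcal E_t=-\int_0^{2\pi}\sum_\pm\pm\,\zeta_\pm^\perp\,g^\pm q\,d\phi .$$
Since $\partial_\phi p_\pm=-2i\zeta_\pm^\perp\cdot\xi$, the divergence of this field has Fourier transform
$$\frac{\hat q(\xi)}2\sum_\pm\pm\int_0^{2\pi}\frac{\partial_\phi p_\pm}{p_\pm}\,d\phi .$$
Fubini's theorem applies here because $\hat q$ is bounded and $1/p_\pm$ is locally integrable, uniformly in $\phi$.

For $\xi=(|\xi|,0)$,
$$p_\pm=|\xi|^2+2|\xi|(\mp\kappa\sin\phi+it\cos\phi).$$
This ellipse has winding number $\pm1$ about the origin if $0<|\xi|<2\kappa$, and winding number $0$ if $|\xi|>2\kappa$. This proves (14).

By (13) and Lemma 1(a), the functions $\mu_\pm-1$, $\mu^*_\pm-1$ and $m_\pm$ are $O(1/t)$ in $L^2_{-2}$. In the same space,
$$m_\pm-g^\pm q=g^\pm\big(q(\mu_\pm-1)-V_1m_\pm\big)=O(t^{-2}). \tag{15}$$
Finally,
$$(-\Delta+2\zeta_\pm\cdot\nabla)(\mu_\pm^*-1)=-V_2\mu^*_\pm . \tag{16}$$
Since $|\zeta_\pm|=O(t)$, Caccioppoli's inequality gives $\nabla\mu^*_\pm=O(1)$ in $L^2_{\rm loc}$. Thus $\mathcal E_t=O(1/t)$ in $L^1_{\rm loc}$. ∎

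### 4.4. Conclusion

Assume the hypothesis of Theorem 2. The solutions in (10) lie in $\mathcal T$, so $I(0)=0$.

At every good $\eta$, the inner integral in (9) vanishes by Proposition 4 and property 2 of Proposition 6. This inner integral is continuous on $Z$, and good points are dense. So it vanishes everywhere.

Hence $I\equiv0$ for all $f_1,f_2$. By (12), $K_t=0$, and so $X_t=0$, for large $t$. Letting $t\to\infty$ in (14) gives $q=0$. This completes the proofs of Theorem 2 and Theorem 1(a). ∎

## 5. Proof of Theorem 3

Fix a disc $\mathcal B\supset\overline D$ centred at the origin and a function $\varrho\in C_c^\infty(\mathcal B)$ equal to $1$ on $\overline D$. Put
$$V_j=v_j+(1-E)\varrho,\qquad q=v_1-v_2,\qquad \omega(r)=r.$$
On $D$ we have $L_{V_j}=-\Delta+v_j-E$. Alessandrini's identity [Al] and interior estimates give
$$\Big|\int qU_1U_2\,dx\Big|\le C\delta\,\|U_1\|_{L^2(\mathcal B)}\|U_2\|_{L^2(\mathcal B)}\qquad\text{whenever }L_{V_j}U_j=0. \tag{17}$$

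**The field $X_t$.** The $V_j$ lie in a fixed compact subset of $L^\infty$ and are supported in $\mathcal B$. The operator $S(\eta)$ and its first derivatives depend continuously on $(\eta,V)$. So $t_*$ and $M$ can be chosen uniformly, and $\Sigma$ and its first derivatives are uniformly bounded for $t\le t_*+1$. They are also uniformly bounded for larger $t$, by Lemma 1.

Consequently, for $f_j\in C_c^\infty(3\mathcal B)$, the families $u_j$ and their first $\eta$-derivatives are bounded in $L^2(\mathcal B)$ by $Ce^{Ct}\|f_j\|_2$. By (9), (10) and (17),
$$|I(t)|\le Ce^{Ct}\delta\,\|f_1\|_2\|f_2\|_2 .$$

The kernel $K_t$ is annihilated by $L_{V_2}$ in $y$. It is also annihilated by $L_{V_1}$ in $x$, because $L_{V_1}\chi_\pm=q\psi_\pm$ and (11) integrates to zero in $\phi$. Apply interior estimates first to $y\mapsto\int K_t(x,y)f_1(x)\,dx$, and then to $x\mapsto\nabla_yK_t(x,y)$. This gives
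$$\|X_t\|_{L^\infty(\mathcal B)}\le Ce^{Ct}\delta .$$

**The error $\mathcal E_t$.** The operators $g^\pm$ commute with derivatives, and $H^2$ is an algebra. So, for large $t$, (13) gives $\mu_\pm-1=O(1/t)$ and $\mu_\pm^*-1=O(1/t)$ in $H^2(2\mathcal B)$. Caccioppoli's inequality for the derivatives of (16) gives $\nabla\mu^*_\pm=O(1)$ in $H^2(\mathcal B)$. These three bounds therefore hold in $L^\infty(\mathcal B)$.

By (13) and (15),
$$\|m_\pm\|_{L^2(\mathcal B)}\le C\|q\|_2/t,\qquad \|m_\pm-g^\pm q\|_{L^2(\mathcal B)}\le C\|q\|_2/t^2 .$$
Hence $\|\mathcal E_t\|_{L^2(\mathcal B)}\le C\|q\|_2/t$.

**Interpolation.** Multiply (14) by $\varrho$. Since $\varrho q=q$ and $\|(1-\Pi_t)q\|_{H^{-1}}\le\|q\|_2/t$, we obtain, for large $t$,
$$\|q\|_{H^{-1}}\le C_1\big(e^{C_1t}\delta+\|q\|_2/t\big).$$
For $\tau\ge1$ we have $\|q\|_2\le2\tau\|q\|_{H^{-1}}+\tau^{-\ell}\|q\|_{H^\ell}$. Taking $\tau=t/(4C_1)$ and absorbing $\frac12\|q\|_2$ gives
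$$\|q\|_2\le C_2\big(e^{C_2t}\delta+t^{-\ell}\big).$$
For small $\delta$, choose $t=\log(1/\delta)/(2C_2)$. For other $\delta$ the $L^2$ estimate is trivial. The $L^\infty$ estimate follows from $\|q\|_\infty\le C\|q\|_2^{1-1/\ell}\|q\|_{H^\ell}^{1/\ell}$. ∎

## 6. Transparent potentials: proof of Theorem 1(b)

This section is independent of §§2–5 and uses its own notation. Assume that (2) fails, and put
$$\Omega(r)=2\omega(r)+\sqrt r .$$
Then $\Omega$ is concave and subadditive, and $\int_1^\infty\Omega(r)r^{-2}dr<\infty$. Let $\mathcal X$ be the Banach space of real continuous radial functions on $\mathbb R^d$ with finite norm $\|V\|=\sup e^{\Omega}|V|$.

For $\nu\ge0$ consider the radial equation
$$\varphi''+r^{-1}\varphi'+(1-V-\nu^2r^{-2})\varphi=0. \tag{18}$$

**Proposition 8.** *For $V\in\mathcal X$ of small norm there is a real function $N[V]$ on $(0,\infty)$, independent of $\nu$, with the following properties. For every $\nu\ge0$, equation (18) has a nonzero solution $\varphi_\nu$, bounded near $0$, such that*
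$$\int_0^\infty V J_\nu\varphi_\nu\,r\,dr=\int_0^\infty(V+N[V])\,J_\nu^2\,r\,dr. \tag{19}$$
*Moreover, $N[0]=0$, and for $V,\tilde V$ of small norm*
$$|N[V]-N[\tilde V]|(\rho)\le C(\|V\|+\|\tilde V\|)\,\|V-\tilde V\|\,(1+\rho^{-1/2})\,e^{-\Omega(\rho)}. \tag{20}$$

*Proof.* **Step 1: a transformation operator.** We adapt the classical construction by Riemann's method (see [Ma]). For real $y\le x$ put
$$r=e^x,\quad s=e^y,\quad \alpha=\frac{x+y}2,\quad \beta=\frac{x-y}2,\quad a=e^\alpha,\quad \xi=a^2,\quad \sigma=\Big(\frac ra-\frac ar\Big)^2 .$$
Primed variables are related in the same way. Direct calculation gives, for $y<x$,
$$P:=\partial_x^2-\partial_y^2+e^{2x}-e^{2y}=(r^2-s^2)(4\partial_\xi\partial_\sigma+1).$$

Let $\mathcal J(z)=J_0(\sqrt z)=\sum_n(-z/4)^n/(n!)^2$. On $[0,\infty)$ we have $|\mathcal J|\le1$ and $|\mathcal J'|\le\frac14$. The function
$$R(x,y;x',y')=\mathcal J\big((\xi-\xi')(\sigma-\sigma')\big)$$
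solves $PR=0$ and equals $1$ on the lines $x\pm y=x'\pm y'$.

Put $j(x)=J_\nu(e^x)$ and $Q(x)=e^{2x}V(e^x)$. Then $|j|\le1$, and (18) becomes
$$\varphi_{xx}+(e^{2x}-\nu^2)\varphi=Q\varphi .$$
Let $\Gamma(\cdot,x')$ solve this equation with $Q=0$ and Cauchy data $(0,1)$ at $x'$. For $y'\le x'\le x$,
$$\Gamma(x,x')\,j(y')=\frac12\int_{|y-y'|\le x-x'}R(x,y;x',y')\,j(y)\,dy. \tag{21}$$
To verify this, differentiate the right side twice in $x$, use $PR=0$, and integrate by parts in $y$. The boundary terms cancel because $R=1$ on the two lines. So both sides solve the same equation, and both have Cauchy data $(0,j(y'))$ at $x=x'$.

On the range of integration in (21), $\xi\ge\xi'$ and $\sigma\ge\sigma'$. Thus $|R|\le1$ there.

Define $K=\sum_{n\ge1}K_n$ by
$$K_1(x,y)=\frac12\int_{-\infty}^\alpha R(x,y;x',x')\,Q(x')\,dx',$$
$$K_{n+1}(x,y)=\int_0^\beta\!\!\int_{-\infty}^\alpha R(x,y;x',y')\,Q(x')\,K_n(x',y')\,d\alpha'd\beta'.$$
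We have $\int_{-\infty}^\alpha|Q|\le C_0\|V\|\min(1,a^2)$. By induction,
$$|K_n|\le\min(1,a^2)\,(C_0\|V\|)^n\,\frac{\beta^{n-1}}{(n-1)!}.$$
The kernel $K_n$ is $n$-linear in $V$, and the corresponding multilinear bound holds as well. Write $k_V(r,a)=K(x,y)$. Since $e^\beta=r/a$ and $n\le 2^{n-1}$, for $\|V\|,\|\tilde V\|\le1/(4C_0)$ we get
$$|k_V-k_{\tilde V}|(r,a)\le C_0\|V-\tilde V\|\min(1,a^2)\,(r/a)^{1/2},\qquad k_0=0. \tag{22}$$

Set
$$\varphi_\nu=j(x)+\int_{-\infty}^xK(x,y)j(y)\,dy=J_\nu(r)+2\int_0^rk_V(r,a)\,J_\nu(a^2/r)\,\frac{da}a. \tag{23}$$
By (22), this function is bounded near $r=0$. By (21) and Fubini's theorem,
$$\varphi_\nu(x)=j(x)+\int_{-\infty}^x\Gamma(x,x')Q(x')\varphi_\nu(x')\,dx'.$$
All the integrals converge absolutely, because $|R|,|j|\le1$. Hence $\varphi_\nu$ is a nonzero solution of (18).

**Step 2: products of Bessel functions.** The function $u(\xi,\sigma)=J_\nu(r)J_\nu(s)$ is continuous on $[0,\infty)^2$ and solves $Pu=0$ in the interior. Also, $u(0,\sigma)$ is constant. Therefore
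$$u(\xi,\sigma)=u(\xi,0)-\frac14\int_0^\xi\!\!\int_0^\sigma u .$$
Iterating this Volterra equation gives
$$J_\nu(r)J_\nu(a^2/r)=J_\nu(a)^2+2\sigma\int_0^a\mathcal J'\big((a^2-\rho^2)\sigma\big)J_\nu(\rho)^2\rho\,d\rho. \tag{24}$$

Substitute (23) and (24) into the left side of (19) and change the order of integration. This gives (19) with
$$N[V](\rho)=\int_\rho^\infty n_V(\rho,r)V(r)\,dr,$$
$$n_V(\rho,r)=\frac{2r\,k_V(r,\rho)}{\rho^2}+4r\int_\rho^rk_V(r,a)\,\sigma\,\mathcal J'\big((a^2-\rho^2)\sigma\big)\frac{da}a .$$
The absolute bounds in Step 3 justify the change of order.

**Step 3: the estimate.** For $\rho\le a\le r$ we have $\sigma\le(r/a)^2$ and $\sigma\le4(r-\rho)^2/\rho^2$. So (22) gives $|n_V-n_{\tilde V}|\le C\|V-\tilde V\|\Lambda$, where
$$\Lambda(\rho,r)=\begin{cases}\rho^{-1/2}(1+r)^{7/2},&\rho<1,\\ (r/\rho)^{3/2}\big(\rho^{-1}+(r-\rho)^3\rho^{-2}\big),&\rho\ge1.\end{cases}$$
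This proves (20) for $\rho<1$.

For $\rho\ge1$, substitute $\sqrt r=\sqrt\rho+v$. Then
$$\frac r\rho\le(1+v)^2,\qquad r-\rho\le\sqrt\rho\,(1+v)^2,\qquad dr\le2\sqrt\rho\,(1+v)\,dv,\qquad \Omega(r)\ge\Omega(\rho)+v.$$
Consequently
$$\int_\rho^\infty\Lambda(\rho,r)e^{-\Omega(r)}dr\le Ce^{-\Omega(\rho)}\int_0^\infty(1+v)^{10}e^{-v}dv,$$
which proves (20). ∎

**Band-limited functions.** We use Ingham's theorem [In]: if $\epsilon(r)$ decreases to $0$ and $\int_1^\infty\epsilon(r)\,dr/r<\infty$, then there is a function $f\not\equiv0$ on $\mathbb R$ with compactly supported Fourier transform and $f(x)=O(e^{-|x|\epsilon(|x|)})$.

Apply it with $\epsilon(r)=\Omega(r)/r$. After a translation and normalization, $f(0)=1$. Let $F_0$ be the average of $\prod_{i=1}^d|f(x_i)|^2$ over rotations. It is real and radial, and $F_0(0)=1$. By subadditivity, $|F_0|\le Ce^{-2\Omega}$. Its Fourier transform is supported in some ball $\{|p|\le b\}$.

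Choose real radial functions $h_0,h_1$ with $\hat h_0,\hat h_1\in C_c^\infty$ and $h_0(0)\ne0$, such that $\hat h_0=0$ and $\hat h_1=1$ on $\{|p|\le b+2\}$. Put $V_0=F_0h_0$ and $\chi=F_0h_1$. Both are $O(e^{-2\Omega})$ and have compactly supported Fourier transforms. Also $V_0\not\equiv0$, and
$$\hat V_0=0,\quad\hat\chi=1\qquad\text{on }\{|p|\le2\}.$$

**The fixed point.** Regard $N[V]$ as a radial function on $\mathbb R^d$. By (20) and subadditivity,
$$\|\chi*(N[V]-N[\tilde V])\|\le C(\|V\|+\|\tilde V\|)\,\|V-\tilde V\| .$$
For small $\varepsilon>0$, the contraction principle on the ball of radius $2\varepsilon\|V_0\|$ in $\mathcal X$ gives a solution of
$$V=\varepsilon V_0-\chi*N[V].$$
It is nonzero because $N[0]=0$.

The Fourier transform of $V$ has compact support, so all derivatives of $V$ are bounded. Interpolating on unit balls with $|V|\le Ce^{-2\omega}$ gives $|\partial^\alpha V|\le C_\alpha e^{-\omega}$. In particular, $V$ is a Schwartz function.

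**Transparency.** The integrable radial function $W=V+N[V]$ satisfies
$$\hat W=\varepsilon\hat V_0+(1-\hat\chi)\widehat{N[V]}=0\qquad\text{on }\{|p|\le2\}.$$
Let $Y$ be a real spherical harmonic of degree $l$, and put $\nu=l+\frac d2-1$. Recall that, for $\vartheta\in S^{d-1}$,
$$\int_{S^{d-1}}e^{\pm ir\theta\cdot\vartheta}\,Y(\theta)\,d\theta=(\pm i)^l(2\pi)^{d/2}r^{1-d/2}J_\nu(r)Y(\vartheta). \tag{25}$$
Integrate $\hat W(\theta'-\theta)=0$ against $Y(\theta)Y(\theta')$. This gives $\int_0^\infty WJ_\nu^2\,r\,dr=0$. By (19),
$$\int_0^\infty VJ_\nu\varphi_\nu\,r\,dr=0 .$$

For fixed $\theta$, the function $r^{d/2-1}\int\psi_V(r\vartheta,\theta)Y(\vartheta)\,d\vartheta$ solves (18) and is bounded near $0$. Equation (18) also has an unbounded solution, behaving like $r^{-\nu}$, or like $\log r$ if $\nu=0$. So this function is a multiple of $\varphi_\nu$. By (1) and (25),
$$\int A_V(\theta',\theta)Y(\theta')\,d\theta'=\mathrm{const}\cdot\int_0^\infty VJ_\nu\varphi_\nu\,r\,dr=0 .$$
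This holds for every $Y$ and every $\theta$, so $A_V\equiv0$. ∎
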